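\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cA{\mathcal{A}}
\newcommand\cG{\mathcal{G}}
\newcommand\cS{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Optimal summability for diffusions with drift in $L_d$]
{On the optimal summability of transition densities of diffusion
processes with drift in $L_{d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Markov quasi-diffusion processes in $\bR^d$ with drift in $L_d$
and a measurable diffusion matrix with eigenvalues in
$[\delta,\delta^{-1}]$. Krylov proved that their transition operators map
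$L_{d_0}$ to $L_\infty$ for some $d_0<d$ depending on the norm of the
drift. We show that, whatever this norm is, the exact range of exponents
is $p>p_*$, where $p_*=p_*(d,\delta)$ is a zero of a Krawtchouk
polynomial. We also settle the endpoint. The largest probability of being
at time one in a set of measure $s$ is of order $s^{1/p_*}$ if
$(d-2)\delta>2$. Otherwise it is of order
$s^{1/p_*}\exp(c\ln^{1-1/d}(1/s))$, with $c$ lying between two positive
constants. Elliptic and parabolic Aleksandrov estimates with drift in
$L_d$ follow in the optimal ranges.
\end{abstract}

\maketitle

\section{Introduction}

We work in $\bR^d$, $d\ge2$, with two given numbers $\delta\in(0,1)$ and
$\|b\|\in(0,\infty)$. The symbol $\bS_\delta$ stands for the symmetric
$d\times d$ matrices with spectrum in $[\delta,\delta^{-1}]$.

\begin{assumption}\label{ass}
The coefficients $a:\bR^d\to\bS_\delta$ and $b:\bR^d\to\bR^d$ are Borel,
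and the $L_d(\bR^d)$-norm of $b$ does not exceed $\|b\|$.
\end{assumption}

Put $L=(1/2)a^{ij}D_{ij}+b^iD_i$. By a \emph{process} we mean a Markov
quasi-diffusion process corresponding to such an $L$ in the sense of
\cite{Kr}. This is a continuous time-homogeneous Markov process
$(x_t,P_x)$ whose transition operators $T_tf(x)=E_xf(x_t)$ satisfy
\begin{equation}\label{def}
\int_0^tT_s|b|\,ds<\infty,\qquad T_tu=u+\int_0^tT_sLu\,ds,
\quad u\in C^2_0(\bR^d).
\end{equation}
At least one process exists for each $L$ (see \cite{Kr1}). Uniqueness is
not assumed.

The central estimate of Krylov's paper \cite{Kr} is its Theorem 4.8: for
some $d_0=d_0(d,\delta,\|b\|)\in(d/2,d)$, all $p\ge d_0$, and $f\ge0$,
\begin{equation}\label{krylov}
T_tf(0)\le Nt^{-d/(2p)}\|e^{-\mu|\cdot|/\sqrt t}f\|_{L_p(\bR^d)} .
\end{equation}
It yields the strong Feller property, the summability of the transition
density, and a parabolic Aleksandrov estimate. Our purpose is to find all
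$p$ for which \eqref{krylov} is true and to describe what happens at the
end of this range.

Earlier forms of \eqref{krylov} are due to Lions \cite{Li}, for bounded
$b$ and $p>d$, and to Fabes and Stroock \cite{FS}, for $b=0$ and some
$p<d$. Later Aleksandrov estimates with exponents below the classical
ones were obtained for drifts in Morrey classes by Dong and Krylov
\cite{DK} and by Krylov \cite{Kr2}. The exponents in these two papers are
not identified, and for $b\in L_d$ the constants in \cite{DK} depend on
more than the norm of $b$.

For $b=0$, the best exponent in the \emph{elliptic} Aleksandrov estimate
is the subject of a conjecture of Pucci \cite{Pu}, stated for matrices
normalized by their trace. It was proved in the plane by Astala, Iwaniec,
and Martin \cite{AIM} and for integer exponents by Kuo and Trudinger
\cite{KT}. In 2026 it was proved in full by Chen, Trudinger, and Wang
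\cite{CTW} and by Hung and Wu \cite{HW}. In the plane, Memana, Trudinger,
and Yung \cite{MTY} obtained an endpoint estimate, with a weight that
degenerates at the extremal matrices.

The work closest to ours is \cite{CTW}, where the elliptic threshold for
the class $\bS_\delta$ is also found. In our notation it is
$\max(p_*,d/2)$. The estimate in \cite{CTW} is for $p$ strictly above this
number, and the drifts it is stated to admit are those in $L_{2p}$, which
is a subcritical class since $2p>d$.

We prove that \eqref{krylov} holds if and only if $p>p_*(d,\delta)$, with
constants depending on $b$ only through $\|b\|$ (Theorem \ref{thm Lp}).
Thus a critical drift of any size costs nothing in the exponent, and the
restriction $p>d/2$ disappears. This is derived from Theorem
\ref{thm main}, which gives two-sided bounds at the endpoint. It shows
that the drift is felt there if and only if $(d-2)\delta\le2$. Theorem
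\ref{thm ABP} contains the resulting Aleksandrov estimates. Coefficients
depending on time are not treated.

Several of our tools come from \cite{CTW}: the Krawtchouk exponent, the
function $\Psi_r$ of Section \ref{sec per}, the use of Morse inequalities
and of an obstacle, the reduction to matrices with two eigenvalues, and
the laminates of Section \ref{sec ex}. Morse theory was used for related
inequalities by \v Sver\'ak \cite{Sv} and Guerra \cite{Gu}. We prove the
versions that we need. To our knowledge, the following steps are new. We
reach the endpoint by adding two functions $\Psi_r$ of different
homogeneity (Lemma \ref{lem matrix}). We then absorb the drift by a
Gronwall argument over the sizes of sets, losing no power (Section
\ref{sec drift}). For $d=2$ and $b=0$ the endpoint bound is in the spirit
of Astala's area distortion theorem \cite{As}.

As for notation, $B_r(x)$ is the open ball, $B_r=B_r(0)$, $|\Gamma|$ is the
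Lebesgue measure of $\Gamma$, and $\av f_\Gamma$ is the mean of $f$ over
$\Gamma$. Periodic means $\mathbb Z^d$-periodic, and $\av f$ is the mean
over a period. For a symmetric matrix $M$ with eigenvalues $\lambda_i$ set
$$
F(M)=\min_{a\in\bS_\delta}a^{ij}M_{ij}
=\delta\sum_i(\lambda_i)_+-\delta^{-1}\sum_i(\lambda_i)_- .
$$
This function is superadditive and $F(M)\le\tr M$. The letters $N$ and
$\mu$ denote positive constants which vary from line to line. Unless we
say otherwise, they depend only on $d,\delta,\|b\|$, and on $p$ if it is
present. The class of processes is invariant under shifts and under the
scaling $x_t\to c^{-1}x_{c^2t}$.

\section{The critical exponent and the main results}\label{sec main}

For $\theta>0$ and $m=0,...,d$ consider the Krawtchouk polynomials
$$
K_m(x,\theta)=\sum_{j=0}^m\binom mj\binom xj\binom dj^{-1}(-1-\theta)^j .
$$
For $1\le m\le d-1$ let $r_m(\theta)$ be the least zero of
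$K_m(\cdot,\theta)$, and define
$$
\theta_m=\delta^2\,\frac{d-m}m,\qquad p_m=r_m(\theta_m),\qquad
p_*=\max_{1\le m\le d-1}p_m .
$$
We will see that $1<p_*<d$ and that
\begin{equation}\label{crit}
p_*=p_1=\frac d{1+(d-1)\delta^2}\quad\text{if }(d-2)\delta\le2,\qquad
p_*>p_1\quad\text{otherwise}.
\end{equation}
Note that $p_*$ may be less than $d/2$. This is so, for instance, if $d=3$
and $\delta^2>1/2$.

For $s\in(0,1]$ introduce
$$
\Omega(s)=\sup P_x(x_1\in\Gamma),
$$
where the supremum is over all $a,b$ satisfying Assumption \ref{ass}, all
corresponding processes, all $x$, and all Borel $\Gamma$ with
$|\Gamma|\le s$. Let $b^*$ be the decreasing rearrangement of $|b|$ and
$$
J(s)=\int_s^1b^*(r)r^{1/d-1}\,dr,\qquad \ell(s)=\ln^{1-1/d}(1/s).
$$
H\"older's inequality gives $J(s)\le\|b\|\ell(s)$.

\begin{theorem}\label{thm main}
Let $s\in(0,1]$.

(i) If $(d-2)\delta>2$, then
$$
N^{-1}s^{1/p_*}\le\Omega(s)\le Ns^{1/p_*}.
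$$

(ii) If $(d-2)\delta\le2$, then
$$
N^{-1}s^{1/p_*}e^{\ell(s)/N}\le\Omega(s)\le Ns^{1/p_*}e^{N\ell(s)}.
$$

(iii) In both cases every process satisfies
$P_x(x_1\in\Gamma)\le Ns^{1/p_*}e^{NJ(s)}$ whenever $|\Gamma|\le s$, and
the value $N^{-1}s^{1/p_*}$ is reached with $b=0$ and smooth $a$.
\end{theorem}

Set $\|f\|_{L_{p,1}}=\int_0^\infty|\{|f|>\lambda\}|^{1/p}\,d\lambda$.

\begin{theorem}\label{thm Lp}
If $p>p_*$, then for any process, $t>0$, $x\in\bR^d$, and Borel $f\ge0$
\begin{equation}\label{Lp}
T_tf(x)\le Nt^{-d/(2p)}\|e^{-\mu|\cdot-x|^2/t}f\|_{L_p(\bR^d)} .
\end{equation}
If $1\le p\le p_*$, there are no $N,\mu>0$ for which \eqref{Lp} or
\eqref{krylov} holds for all smooth $a$, even with $b=0$.

Estimate \eqref{Lp} does hold for $p=p_*$, with $L_{p_*,1}$ in place of
$L_p$, if $(d-2)\delta>2$. The same is true for any $\delta$ if
$b\in L_{d,1}$, with $N$ depending also on $\|b\|_{L_{d,1}}$.
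\end{theorem}

In particular, the transition densities belong to $L_q$ for all
$q<p_*/(p_*-1)$, and by Young's inequality $T_t$ is bounded in $L_p$,
uniformly in $t$, for all $p>p_*$.

\begin{theorem}\label{thm ABP}
Let $D\subset B_R$ be a domain and $R,T\in(0,\infty)$.

(i) If $p>\max(p_*,d/2)$ and $u\in W^2_{p,\loc}(D)\cap C(\bar D)$, then in
$D$
$$
u\le\sup_{\partial D}u+NR^{2-d/p}\|(Lu)_-\|_{L_p(D)} .
$$

(ii) If $p>\max(p_*,d/2+1)$, $C=(0,T)\times D$, and
$u\in W^{1,2}_{p,\loc}(C)\cap C(\bar C)$, then in $C$
$$
u\le\sup_{\partial C\setminus(\{0\}\times D)}u
+NT^{1-(d+2)/(2p)}\|(\partial_tu+Lu)_-\|_{L_p(C)} .
$$

Each estimate is false for all other $p\ge1$.
\end{theorem}

The proofs are completed in Sections \ref{sec drift} and \ref{sec ex}.
They use the following classical properties of $K_m$ (see \cite{Sz},
\S\S2.82, 3.3, 3.41, 7.72, and \cite{KLS}, \S9.11).

(a) The $K_m(\cdot,\theta)$ are orthogonal on $\{0,...,d\}$ with weights
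$\pi_i=\binom di\theta^{-i}$. Hence their zeros are simple, lie in
$(0,d)$, and interlace. There is an integer strictly between any two zeros
of $K_m$. In particular, $1<p_1\le p_*<d$.

(b) The number $r_m(\theta)$ is the minimum of
$\sum_iiq^2(i)\pi_i/\sum_iq^2(i)\pi_i$ over nonzero polynomials $q$ of
degree less than $m$. The derivative of this quotient in $\theta$ is
$-\theta^{-1}$ times the variance of the normalized measure $q^2\pi$, which
is not a point mass. By compactness, for $\theta<\theta'$ in a closed
interval of $(0,\infty)$,
\begin{equation}\label{mono}
r_m(\theta)-r_m(\theta')\ge c(\theta'-\theta),
\end{equation}
where $c>0$ depends only on $d$ and the interval. Also $r_m$ is
continuous.

(c) For a sequence $w$ put
$$
(\cA w)_i=\frac{(d-i)(w_i-w_{i+1})+i\theta(w_i-w_{i-1})}{1+\theta}.
$$
The three-term recurrence says that $w_i=K_i(x,\theta)$ satisfies
$\cA w=xw$. Let $r=r_m(\theta)$ and $\kappa_i=\pi_iK_i(r,\theta)$. Then
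$\kappa_0=1$, and $\kappa_i>0$ for $i<m$ by interlacing. Since
$\pi_i(d-i)=\pi_{i+1}(i+1)\theta$, for any $w_0,...,w_m$ we get
\begin{equation}\label{pair}
\sum_{i<m}\kappa_i(\cA w)_i=r\sum_{i<m}\kappa_iw_i
-\frac{d-m+1}{1+\theta}\,\kappa_{m-1}w_m .
\end{equation}

\begin{proof}[Proof of \eqref{crit}]
The value of $p_1$ is immediate. Let $2\le m\le d-1$, $\theta=\theta_m$,
$z=p_1\delta^2\in(0,1)$, and $w_i=(m-i)z^i$. For $j=m-i\in\{1,...,m\}$ we
compute
$$
(1+\theta)(\cA w)_i/w_i=h(j):=\text{const}+\alpha j+\beta/j,
$$
where $\alpha=(1-z)(1+\theta/z)>0$ and $\beta=(d-m)z-m\theta/z$. Moreover,
$$
h(m)=d(1-z+z/m)=(1+\theta)p_1,\qquad
h(m)-h(j)=(m-j)\big(\alpha-\beta/(mj)\big).
$$
The quantity
$$
m\alpha-\beta=m-dz+(d-m)\big(2+(d-2)\delta^2\big)/d
$$
increases with $m$, and for $m=2$ it equals
$$
\frac{(d-1)(1-\delta^2)\big(4-(d-2)^2\delta^2\big)}{d(1+(d-1)\delta^2)} .
$$
If $(d-2)\delta\le2$, we conclude that $\cA w\le p_1w$, and \eqref{pair}
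gives $p_m\le p_1$. If $(d-2)\delta>2$, then for $m=2$ we have
$h(1)>h(2)$, and \eqref{pair} gives $p_2>p_1$.
\end{proof}

\section{Some results from \protect\cite{Kr} and their consequences}

Fix a process, let $\tau_r(x)$ be its first exit time from $B_r(x)$, and
set $\mathcal Rf=\int_0^\infty e^{-t}T_tf\,dt$. We need the following
facts from \cite{Kr}, in which $d_0\in(d/2,d)$ is the exponent of that
paper.

The process is strong Markov (Corollary 4.2), and it satisfies It\^o's
equation with coefficients $\sqrt a$ and $b$ (Theorem 2.1). For Borel
$f\ge0$ and $r,t>0$ (Theorems 3.2, 3.3 and estimate (3.9)),
\begin{gather}
E_x\int_0^{\tau_r(x)}f(x_t)\,dt\le Nr^{2-d/d_0}\|f\|_{L_{d_0}(B_r(x))},
\label{K1}\\
\mathcal Rf(x)\le N\|e^{-\mu|\cdot-x|}f\|_{L_{d_0}(\bR^d)},\label{K2}\\
P_x(\tau_r(x)\le t)\le2e^{-\mu r^2/t}.\label{K3}
\end{gather}
If $|x-y|<r/2$ and $r^2/2\le t\le r^2$, then (Theorem 3.9)
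\begin{equation}\label{K4}
P_x\big(x_t\in B_{r/(2d)}(y),\,\tau_r(y)>t\big)\ge N^{-1}.
\end{equation}
A bounded Borel function $u(t,x)$ is called caloric in a set if, in each
cylinder whose closure lies in this set, it equals its expected value at
the exit point of the space-time process. If $u\ge0$ is caloric in
$[0,2r^2]\times\bar B_r(y)$, then (Theorem 6.1)
\begin{equation}\label{K5}
u(r^2,y)\le Nu(0,x),\qquad|x-y|\le r/2 .
\end{equation}

Our main object is the measure
$$
g(\Gamma)=\int_{\bR^d}\mathcal RI_\Gamma(x)\,dx .
$$
By \eqref{K2}, $\int f\,dg\le N\|f\|_{L_{d_0}}$ if $f$ vanishes outside a
unit ball. So $g$ is absolutely continuous and $g(B_1(y))\le N$.

\begin{lemma}\label{lem g}
(i) If $u\in C^2_0(\bR^d)$ and $u\le0$, then
\begin{equation}\label{adj}
\int F(D^2u)\,dg\le2\int|u|\,dx+2\int|b|\,|Du|\,dg .
\end{equation}

(ii) For any cube $Q$ with side at most $1$ and Borel $h\ge0$,
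\begin{equation}\label{RH}
\int_Qh\,dg\le N\av{h^{d_0}}_Q^{1/d_0}\,g(Q).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{def} we have $\mathcal RLu=\mathcal Ru-u\le|u|$. Integrating this
and using $2Lu\ge F(D^2u)-2|b||Du|$, we get (i).

Let $Q$ have center $y$ and side $l$, and put $\tau=\tau_{dl}(y)$. For
$x\in\bar Q$, estimates \eqref{K1} and \eqref{K4} give
$$
E_x\int_0^\tau e^{-t}(hI_Q)(x_t)\,dt\le Nl^2\av{h^{d_0}}_Q^{1/d_0},\qquad
E_x\int_0^\tau e^{-t}I_Q(x_t)\,dt\ge N^{-1}l^2 .
$$
The process visits $Q$ only during the successive intervals which start
when it enters $\bar Q$ and end when it next leaves $B_{dl}(y)$. Summing
over these intervals with the help of the strong Markov property, we find
$\mathcal R(hI_Q)\le N\av{h^{d_0}}_Q^{1/d_0}\mathcal RI_Q$. Integration
yields (ii).
\end{proof}

\begin{lemma}\label{lem T}
For bounded Borel $f\ge0$ we have $T_1f\le N\int f\,dg$. If $f$ vanishes
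outside $B_1(y)$, then also
\begin{equation}\label{loc}
T_1f(x)\le Ne^{-\mu|x-y|^2}\sup T_1f .
\end{equation}
\end{lemma}

\begin{proof}
For $r\in[1/2,1]$ the function $T_{1+r^2-t}f(x)$ is caloric in
$[0,2r^2]\times\bR^d$. By \eqref{K5}, $T_1f(z)\le NT_{1+r^2}f(x)$ if
$|x-z|\le1/4$. Integrating in $r^2$ and $x$ we get the first assertion.

In \eqref{loc} we may assume that $|x-y|\ge4$. Stop the process when it
hits $\bar B_3(y)$. Then \eqref{K3} gives
$$
T_1f(x)\le2e^{-\mu(|x-y|-3)^2}\sup\{T_tf(z):t\le1,\ |z-y|=3\}.
$$
For such $t$ and $z$ the function
$u(s,x)=T_{1+t-s}f(x)I_{s\le1+t}$ is caloric in $[0,2]\times\bar B_1(z)$,
because $f=0$ in $\bar B_1(z)$. Hence
$T_tf(z)\le NT_{1+t}f(z)\le N\sup T_1f$.
\end{proof}

\section{An endpoint inequality for periodic functions}\label{sec per}

The following theorem is the source of the exponent $p_*$. The constants
in this section and the next one depend only on $d$ and $\delta$.

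\begin{theorem}\label{thm per}
Let $c>0$, let $\phi\in C^2$ and $f$ be periodic, $0\le f\le1$, and
$F(cI+D^2\phi)\le f$. Then $c^{p_*}\le N\av f$.
\end{theorem}

Three lemmas precede the proof. Put $k=\lfloor p_*\rfloor$ and
$\bar p=(p_*+k+1)/2$, so that $1\le k\le p_*<\bar p<k+1\le d$. Below $r$ is
either $p_*$ or $\bar p$.

For $\lambda\in\bR^n$, $k\le n\le d$, let
$\lambda_{[1]}\ge...\ge\lambda_{[n]}$ be its ordered coordinates, with
$\lambda_{[0]}=\infty$ and $\lambda_{[n+1]}=-\infty$. Let $e_j(\lambda)$ be
the $j$th elementary symmetric function divided by $\binom nj$. Symmetric
functions of $\lambda$ are applied to matrices through their eigenvalues.

Let $\cG_k=\{e_1>0,...,e_k>0\}$ be G\aa rding's cone. Recall (see
\cite{CNS}) that it is open and convex, both as a set of vectors and as a
set of matrices, and that it contains all positive definite matrices. Also
$\lambda_{[k]}>0$ in $\cG_k$, and $e_k=0$ on $\partial\cG_k$. For $t>0$ and
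$\lambda\in\cG_k$ define
$$
H_r(t,\lambda)=\sum_{j=0}^n\binom rjt^{r-j}e_j(\lambda-t),\qquad
\Psi_r(\lambda)=H_r(\lambda_{[k]},\lambda),
$$
where $\lambda-t=(\lambda_1-t,...,\lambda_n-t)$. For noninteger $r$,
$\Psi_r$ is a positive multiple of the function $Q_{n,k,r}$ of \cite{CTW}.
It is homogeneous of degree $r$, and $\Psi_r(cI)=c^r$.

Since $\partial_te_j(\lambda-t)=-je_{j-1}(\lambda-t)$, the derivative of
$H_r$ telescopes:
\begin{equation}\label{dH}
\partial_tH_r(t,\lambda)=(-1)^{n-k}c_r\,t^{r-n-1}\prod_{i=1}^n(\lambda_i-t),
\qquad c_r=\Big|(r-n)\binom rn\Big| .
\end{equation}
Looking at the sign of the product, we see that
\begin{equation}\label{max}
\Psi_r(\lambda)\ge H_r(t,\lambda)\quad\text{if}\quad t>0,\quad
\lambda_{[k+1]}\le t\le\lambda_{[k-1]} .
\end{equation}

\begin{lemma}\label{lem up}
On $\cG_k\subset\bR^d$ we have $\Psi_r\le Ne_k^{r/k}$. If $k=1$, then
$\Psi_r(\lambda)\to-\infty$ as $|\lambda|\to\infty$ with $e_1(\lambda)$
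fixed.
\end{lemma}

\begin{proof}
Let $\lambda\in\cG_k\subset\bR^n$, $n>k$, and let $\lambda'\in\bR^{n-1}$
consist of the critical points of $\prod_i(x-\lambda_i)$. Then
$e_j(\lambda'-t)=e_j(\lambda-t)$ for $j<n$ and all $t$. Thus
$\lambda'\in\cG_k$, and by Rolle's theorem
$\lambda'_{[k]}\le\lambda_{[k]}\le\lambda'_{[k-1]}$. As
$e_n(\lambda-\lambda_{[k]})=0$, \eqref{max} gives
$$
\Psi_r(\lambda)=H_r(\lambda_{[k]},\lambda')\le\Psi_r(\lambda').
$$
Repeating this, we get $\Psi_r(\lambda)\le\Psi_r(\nu)$, where
$\nu_1\ge...\ge\nu_k>0$ and $\nu_1\cdots\nu_k=e_k(\lambda)$. Here
$$
0\le\nu_k^{r-j}e_j(\nu-\nu_k)\le\nu_k^{r-k}\nu_1\cdots\nu_k
\le e_k^{r/k}(\lambda),
$$
which proves the first assertion.

If $k=1$, stop at $n=2$ instead. This gives
$\Psi_r(\lambda)\le y^{r-1}(re_1-(r-1)y)$ with
$y=e_1+(e_1^2-e_2)^{1/2}$. It remains to note that $r>1$ and that
$y\to\infty$ as $|\lambda|\to\infty$ with $e_1$ fixed.
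\end{proof}

From now on $n=d$.

\begin{lemma}\label{lem morse}
If $c>0$, $\phi$ is smooth and periodic, and $M=cI+D^2\phi\in\cG_k$
everywhere, then $\av{\Psi_r(M)}\ge c^r$.
\end{lemma}

\begin{proof}
Put $\chi_t(M)=(-1)^{k-1}\det(tI-M)I_{t>\lambda_{[k]}(M)}$. By \eqref{dH},
for large $T$,
$$
\Psi_r(M)=H_r(T,M)+c_r\int_0^T\chi_t(M)t^{r-d-1}\,dt,
$$
and the same holds for $cI$. Sums of principal minors of a Hessian are null
Lagrangians, so that $\av{H_r(T,M)}=H_r(T,cI)$. Therefore it suffices to
prove that $\av{\chi_t(M)}\ge\chi_t(cI)$ for $t\ne c$.

Let $w=(t-c)|x|^2/2-\phi$, so that $D^2w=tI-M$. For almost every $y$ the
function $w-y\cdot x$ has finitely many critical points, all nondegenerate.
Let $n_i(y)$ be the number of those of index $i$. At such a point,
$t>\lambda_{[k]}(M)$ means that $i<k$. Since
$Dw(x+z)=Dw(x)+(t-c)z$ for $z\in\mathbb Z^d$, the area formula gives
$$
\av{\chi_t(M)}=\int_{(t-c)[0,1)^d}S(y)\,dy,\qquad
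S=\sum_{i<k}(-1)^{k-1-i}n_i .
$$

We use the strong Morse inequalities (\cite{Mi}, \S5). If a function on
$\bR^d$ tends to $+\infty$ at infinity and has finitely many critical
points, all nondegenerate and $m_i$ of them of index $i$, then
$\sum_{i\le l}(-1)^{l-i}m_i\ge(-1)^l$, with equality for $l=d$.

For $t>c$ they give $S\ge(-1)^{k-1}$, whence
$\av{\chi_t(M)}\ge(-1)^{k-1}(t-c)^d=\chi_t(cI)$. For $t<c$ we apply them to
$y\cdot x-w$ with $l=d-k$ and $l=d$:
$$
\sum_{i\ge k}(-1)^{i-k}n_i\ge(-1)^{d-k}=\sum_{i\ge0}(-1)^{i-k}n_i .
$$
Hence $S\ge0$, while $\chi_t(cI)=0$.
\end{proof}

Introduce
$$
U=\Psi_{p_*}+\Psi_{\bar p}.
$$
The first term alone is of size $F(M)|M|^{p_*-1}$ near the extremal
matrices. The second term cancels this growth.

\begin{lemma}\label{lem matrix}
If $M\in\cG_k$ and $F(M)\le1$, then $U(M)\le NF(M)_+$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the vector of eigenvalues and $m\le d-k$ the number of the
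negative ones. If $m=0$, then $|M|\le NF(M)$ and Lemma \ref{lem up}
suffices. So let $m\ge1$ and $U(\lambda)>0$.

\emph{Step 1.} Split the indices into two blocks, those with
$\lambda_i\ge0$ and those with $\lambda_i<0$. We claim that averaging
$\lambda$ over each block does not decrease $U$.

Consider the vectors in $\cG_k$ which have the same block sums as $\lambda$
and for which $U\ge U(\lambda)$. By Lemma \ref{lem up} they form a compact
subset of $\cG_k$. (For $k\ge2$ boundedness follows from $e_2>0$.) Among
the maximizers of $U$ on this set take $\nu$ of least norm.

Suppose that $\nu_i>\nu_j$ for two indices in one block. Let $\nu^\tau$ be
obtained by replacing these coordinates with $\nu_i-\tau$ and
$\nu_j+\tau$, and put $t=\nu_{[k]}$. Only one coordinate goes up and only
one goes down. Hence at least $k-1$ coordinates of $\nu^\tau$ are $\ge t$,
and at most $k$ are $>t$. The function
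$H=H_{p_*}(t,\cdot)+H_{\bar p}(t,\cdot)$ is symmetric and affine in each
coordinate. So \eqref{max} gives, for small $|\tau|$ and a constant
$\alpha$,
$$
U(\nu)\ge U(\nu^\tau)\ge H(\nu^\tau)
=U(\nu)+\alpha\big(\tau(\nu_i-\nu_j)-\tau^2\big).
$$
This forces $\alpha=0$. Then for small $\tau>0$ the vector $\nu^\tau$ is a
maximizer of smaller norm, which is impossible. Thus $\nu$ is constant on
the blocks, as claimed.

\emph{Step 2.} We have $\nu=xv$, where $x>0$ and $v\in\cG_k$ has $d-m\ge k$
coordinates equal to $1$ and $m$ coordinates equal to some $-\theta<0$.
Directly from the definitions, $e_j(v)=K_m(j,\theta)$ and
$$
U(\nu)=x^{p_*}K_m(p_*,\theta)+x^{\bar p}K_m(\bar p,\theta),\qquad
F(M)=xm(\theta_m-\theta)/\delta .
$$
Since $K_m(j,\theta)>0$ for $j=0,...,k$, property (a) of Section
\ref{sec main} implies that $r_m(\theta)>k$. The same property shows that,
for any $\theta'$,
\begin{equation}\label{sign}
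k\le r_m(\theta')\le p_*\quad\Longrightarrow\quad
K_m(p_*,\theta')\le0,\quad K_m(\bar p,\theta')<0,
\end{equation}
because the next zero, if there is one, exceeds $k+1$.

If $p_m\ge k$, put $\theta^\circ=\theta_m$. Otherwise let
$\theta^\circ\in(\theta,\theta_m)$ be the solution of
$r_m(\theta^\circ)=k$. In both cases $\theta^\circ$ depends only on
$d,\delta,m$, and $k\le r_m(\theta^\circ)\le p_*$.

If $\theta\ge\theta^\circ$, then \eqref{sign} applies to $\theta$ and gives
$U(\nu)<0$, which is excluded. So $\theta<\theta^\circ$, and
$0<x(\theta^\circ-\theta)\le F(M)\le1$. Now we use \eqref{sign} at
$\theta^\circ$ and the Lipschitz continuity of $K_m$ in $\theta$:
\begin{align*}
U(\nu)&\le N(\theta^\circ-\theta)(x^{p_*}+x^{\bar p})-N^{-1}x^{\bar p}\\
&\le F(M)\big[N(x^{p_*-1}+x^{\bar p-1})-N^{-1}x^{\bar p}\big].
\end{align*}
The expression in brackets is bounded from above on $(0,\infty)$, and the
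lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm per}]
Let $\cS$ be the set of continuous periodic $\psi\le\phi$ such that
$cI+D^2\psi\in\bar\cG_k$ in the sense of distributions. The latter means
that $c|x|^2/2+\psi$ is subharmonic for each constant operator
$\alpha^{ij}D_{ij}$ with positive definite $\alpha$ in the cone dual to
$\cG_k$. Hence $\cS$ is convex and closed under taking maxima. It contains
the constant $\min\phi$.

Let $\psi=\sup\cS$. For a constant $N_\phi$ depending on $\phi$, the set
$\cS$ is invariant under the map $v\to v(\cdot+h)-N_\phi|h|$. So $\psi$ is
Lipschitz, and then $\psi\in\cS$ by the mean value inequality. Next,
$$
(1/2)\big(\psi(\cdot+h)+\psi(\cdot-h)\big)-N_\phi|h|^2\in\cS ,
$$
so that $D^2\psi\le2N_\phi I$. Since also $\Delta\psi\ge-cd$, we have
$\psi\in C^{1,1}$.

Put $M=cI+D^2\psi$. Almost everywhere on $\{\psi=\phi\}$ we have
$D^2\psi=D^2\phi$, and hence $F(M)\le f$. Almost everywhere on
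$\{\psi<\phi\}$ we have $M\in\partial\cG_k$. Indeed, suppose that
$\psi(x_0)<\phi(x_0)$, that $\psi$ has a second order Taylor polynomial $q$
at $x_0$, and that $M(x_0)\in\cG_k$. For small $\varepsilon$, and then
small $\rho$, replace $\psi$ in $B_\rho(x_0)$, and periodically, with
$$
\max\big(\psi,\ q+\varepsilon(\rho^2/2-|x-x_0|^2)\big).
$$
This gives an element of $\cS$ which exceeds $\psi$ at $x_0$, a
contradiction.

By Lemma \ref{lem up}, the function $U_+$ extended by zero to
$\partial\cG_k$ is continuous in $\bar\cG_k$. Let $\psi^\varepsilon$ be
mollifications of $\psi$. The matrices
$M_\varepsilon=(c+\varepsilon)I+D^2\psi^\varepsilon$ lie in $\cG_k$, are
bounded, and converge to $M$ almost everywhere. By Lemmas \ref{lem morse}
and \ref{lem matrix},
$$
c^{p_*}\le\lim_{\varepsilon\downarrow0}\av{U_+(M_\varepsilon)}
=\av{U_+(M)}\le N\av f .\qedhere
$$
\end{proof}

\section{A test function and its gradient}

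We use the standard theory of the concave uniformly elliptic operator $F$
(see \cite{CC}). For smooth $f$ and continuous boundary data, the Dirichlet
problem for $F(D^2u)=f$ in a ball $B$ has a solution in
$C^2(B)\cap C(\bar B)$, and the comparison principle holds. If
$F(D^2w)=0$ in $B_1$, then for some $\alpha=\alpha(d,\delta)>0$
\begin{equation}\label{C1a}
\|w\|_{C^{1,\alpha}(B_{1/2})}\le N\|w\|_{L_1(B_1)} .
\end{equation}
Finally, for smooth periodic $f$ there are a constant $\kappa$ and a
periodic $\phi\in C^2$ with $F(D^2\phi)=f-\kappa$ (see \cite{Ev}; the
smoothness comes from \cite{CC}).

\begin{lemma}\label{lem bar}
Let $f$ be smooth, $0\le f\le1$, and $B=B_r(x)$. There is
$v\in C^2(\bar B)$ such that $v\le0$ and $F(D^2v)\ge f$ in $B$, and
$$
\av{|v|}_B\le Nr^2\av f_{B_{2r}(x)}^{1/p_*}.
$$
\end{lemma}

\begin{proof}
By scaling, let $x=0$ and $r=1/4$. Multiply $f$ by a cutoff function
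supported in $B_{1/2}$ and equal to $1$ on $B$. Extend the product
periodically, call it $\tilde f$, and solve $F(D^2\phi)=\tilde f-\kappa$.
Looking at a maximum point of $\phi$ we see that $\kappa\ge0$. With
$c=\kappa\delta/d$ we have $F(cI+D^2\phi)\le\tilde f$. Theorem
\ref{thm per} now gives $\kappa\le N\av f_{B_{1/2}}^{1/p_*}$.

Since $\Delta\phi\ge-\kappa$, the mean value inequality at a maximum point
of $\phi$, in a ball containing a period cell, yields
$\av{\max\phi-\phi}\le N\kappa$. So we can take
$v=\phi-\max\phi+\kappa(|x|^2-r^2)/(2d\delta)$.
\end{proof}

The gradient bound in the next lemma is a potential estimate of the kind
found in \cite{DKM}. Since $p_*$ may be less than $d/2$, we compare
solutions in $L_1$ and not in $L_\infty$.

\begin{lemma}\label{lem test}
Let $f\in C_0^\infty(B_1)$, $0\le f\le1$, and $s=\int f\,dx$. There is
$u\in C^2_0(B_3)$, $u\le0$, such that
\begin{gather}
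F(D^2u)\ge f-Ns^{1/p_*}I_{B_3},\qquad\int|u|\,dx\le Ns^{1/p_*},
\label{test1}\\
|Du(x)|\le N\sum_{i\ge0}2^{-i}\av f_{B_{2^{2-i}}(x)}^{1/p_*}.\label{test2}
\end{gather}
\end{lemma}

\begin{proof}
Let $F(D^2u_0)=f$ in $B_4$ and $u_0=0$ on $\partial B_4$. By comparison
and Lemma \ref{lem bar}, $u_0\le0$ and $\int|u_0|\,dx\le Ns^{1/p_*}$. By
\eqref{C1a},
\begin{equation}\label{ann}
|u_0|+|Du_0|\le Ns^{1/p_*}\quad\text{in }B_3\setminus B_2 .
\end{equation}

Fix $x\in B_3$. For $r\le1$ put
$$
\Phi(r)=\min_lr^{-1}\av{|u_0-l|}_{B_r(x)},\qquad
e(r)=\av f_{B_{2r}(x)}^{1/p_*},
$$
the minimum being over affine $l$. Let $F(D^2w)=0$ in $B_r(x)$ with
$w=u_0$ on the boundary. With $v$ from Lemma \ref{lem bar}, superadditivity
and comparison give $w+v\le u_0\le w$. Therefore
$\av{|u_0-w|}_{B_r(x)}\le Nr^2e(r)$. Applying \eqref{C1a} to $w-l$, we get
for $\vartheta\le1/2$
$$
\Phi(\vartheta r)\le N_1\vartheta^\alpha\Phi(r)+N\vartheta^{-d-1}re(r).
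$$
Fix $\vartheta$, a power of $1/2$, with $N_1\vartheta^\alpha\le1/2$. Then
$$
\sum_{j\ge0}\Phi(\vartheta^j)\le2\Phi(1)
+N\sum_{j\ge0}\vartheta^je(\vartheta^j).
$$
Let $l_j$ be a minimizer for $r=\vartheta^j$. We have
$$
|Dl_0|+\Phi(1)\le Ns^{1/p_*},\qquad
|Dl_{j+1}-Dl_j|\le N\big(\Phi(\vartheta^j)+\Phi(\vartheta^{j+1})\big),
$$
and $Dl_j\to Du_0(x)$. The term $i=0$ in \eqref{test2} is a constant times
$s^{1/p_*}$. Hence $u_0$ satisfies \eqref{test2} in $B_3$.

Take $u=\zeta u_0$, where $\zeta\in C_0^\infty(B_3)$, $0\le\zeta\le1$, and
$\zeta=1$ on $B_2$. The terms containing derivatives of $\zeta$ are
controlled by \eqref{ann}.
\end{proof}

\section{Estimating the probability of sets of small measure}
\label{sec drift}

Define
$$
\omega(s)=\sup\{g(\Gamma):|\Gamma|\le s,\ \Gamma\subset B_{1/2}(y),\
y\in\bR^d\},\qquad\bar\omega(r)=\sup_yg(B_r(y)).
$$
We will often use the following consequence of cutting a set into pieces:
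if $S\subset B_N$ and $|S|\le Ns$, then $g(S)\le N\omega(s)$. All our upper
bounds follow from the next result.

\begin{theorem}\label{thm g}
For $s\in(0,1]$ we have
\begin{equation}\label{om}
\omega(s)\le Ns^{1/p_*}e^{NJ(s)},\qquad
\bar\omega(s^{1/d})\le Ns^{1/p_1}e^{NJ(s)} .
\end{equation}
If $p_*>p_1$, then $\omega(s)\le Ns^{1/p_*}$.
\end{theorem}

The size of the drift on sets of measure $2^{-jd}$ is measured by
$$
\beta_j=2^{-j}\Big(2^{jd}\int_0^{2^{-jd}}(b^*)^{d_0}\,dr\Big)^{1/d_0},
\qquad j=0,1,...
$$

\begin{lemma}\label{lem beta}
(i) We have $\sum_{j=0}^n\beta_j\le N+NJ(2^{-nd})$.

(ii) If $S\subset B_3$ is Borel and $|S|\le N2^{-jd}$, then
$$
\int_S|b|\,dg\le N2^j\beta_j\,\omega(2^{-jd}).
$$
If $S=B_{3\cdot2^{-j}}$, the last factor can be replaced with
$\bar\omega(2^{-j})$.
\end{lemma}

\begin{proof}
(i) Put $h_i=2^{-i}b^*(2^{-(i+1)d})$. Since $b^*(r)\le\|b\|r^{-1/d}$, we
have $h_i\le2\|b\|$. By monotonicity of $b^*$,
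$$
\beta_j\le\sum_{i\ge j}2^{-(i-j)(d/d_0-1)}h_i,\qquad
h_i\le N\int_{2^{-(i+2)d}}^{2^{-(i+1)d}}b^*(r)r^{1/d-1}\,dr .
$$
As $d_0<d$, it follows that
$\sum_{j\le n}\beta_j\le N+N\sum_{i\le n-2}h_i\le N+NJ(2^{-nd})$.

(ii) We may assume that $S$ lies in a unit dyadic cube and that
$|S|\le s:=2^{-jd}$. Put $h=|b|I_S$ and $\lambda=2^j\beta_j$. Then
$\int h^{d_0}dx\le s\lambda^{d_0}$. Let $Q_i$ be the maximal dyadic
subcubes on which the mean of $h^{d_0}$ exceeds $\lambda^{d_0}$. These
means are at most $2^d\lambda^{d_0}$, we have $\sum|Q_i|\le s$, and
$h\le\lambda$ almost everywhere outside $\bigcup Q_i$. By \eqref{RH},
$$
\int h\,dg\le\lambda g(S)+N\lambda g\Big(\bigcup Q_i\Big)
\le N\lambda\omega(s).
$$
If $S$ is the ball, cover it by $N$ cubes of side $2^{-j}$ and apply
\eqref{RH} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm g}]
It suffices to consider $s=2^{-nd}$, $n\ge0$.

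\emph{Step 1: arbitrary sets.} Let $\Gamma\subset B_{1/2}$ be compact and
$|\Gamma|\le2^{-nd}$. Take $f\in C^\infty_0(B_1)$ with $I_\Gamma\le f\le1$
and $\int f\,dx\le2^{1-nd}$, and take $u$ from Lemma \ref{lem test}. By
\eqref{adj} and \eqref{test1},
\begin{equation}\label{basic}
g(\Gamma)\le N2^{-nd/p_*}+2\int|b|\,|Du|\,dg .
\end{equation}

Let $\mathbb Mf$ be the Hardy--Littlewood maximal function of $f$. Put
$S_0=B_3$ and $S_j=B_3\cap\{\mathbb Mf>2^{(j-1-n)d}\}$ for $1\le j\le n$.
The maximal inequality gives $|S_j|\le N2^{-jd}$. If $j$ is the largest
index for which $x\in S_j$, then $\mathbb Mf(x)\le2^{(j-n)d}$; for $j=n$
this holds because $f\le1$. Therefore the $i$th mean in \eqref{test2} is at
most $N2^{(\min(i,j)-n)d}$. Since $p_*<d$, summation in $i$ yields
\begin{equation}\label{grad}
|Du|\le N2^{-nd/p_*}\sum_{j=0}^n2^{j(d/p_*-1)}I_{S_j}.
\end{equation}

Substitute this in \eqref{basic}, use Lemma \ref{lem beta} (ii), and take
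the supremum over $\Gamma$ and over the center of the ball. For
$y_n=2^{nd/p_*}\omega(2^{-nd})$ we obtain
$$
y_n\le N+N\sum_{j=0}^n\beta_jy_j .
$$
The coefficient of $y_n$ on the right need not be small. However, $\omega$
is monotone, so that $y_j\le2^dy_{j-1}$, and also $y_0+\beta_0\le N$. Hence
$$
y_n\le N+N\sum_{j=1}^n\beta_jy_{j-1}.
$$
The discrete Gronwall inequality gives
$y_n\le N\exp(N\sum_{j\le n}\beta_j)$. With Lemma \ref{lem beta} (i) this
proves the first estimate in \eqref{om}.

\emph{Step 2: balls.} Put $r=2^{-n}$ and
$\gamma=d/p_1=1+(d-1)\delta^2\in(1,d)$. Let $v$ be the radial function
vanishing on $\partial B_3$ with
$$
Dv=hx,\qquad h=(1+|x|^2/r^2)^{-\gamma/2}.
$$
With $t=|x|^2/(r^2+|x|^2)$, the eigenvalues of $D^2v$ are $h(1-\gamma t)$
and, $d-1$ times, $h$. So
$$
F(D^2v)=h\min\big(\delta(d-\gamma t),\ \delta^{-1}\gamma(1-t)\big)
\ge N^{-1}I_{B_r}.
$$
Also $v\le0$ in $B_3$ and $|Dv|\le Nr^\gamma(r+|x|)^{1-\gamma}$. Take
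$u=N\zeta v$, with $\zeta$ as in Lemma \ref{lem test}. Then \eqref{basic}
and \eqref{grad} hold with $\Gamma=B_r$, with $p_1$ in place of $p_*$, and
with $S_j=B_{3\cdot2^{-j}}$. The rest of Step 1 now applies to
$y_n=2^{n\gamma}\bar\omega(2^{-n})$ and proves the second estimate in
\eqref{om}.

\emph{Step 3: the case $p_*>p_1$.} We return to $\Gamma,f,u$ of Step 1 and
show that the integral in \eqref{basic} is at most $N2^{-nd/p_*}$. Let $Q$
run through the dyadic cubes of side $2^{-i}$ that meet $B_3$, and let
$q=p_*/(p_*-1)$. By \eqref{RH},
$\int_Q|b|\,dg\le N2^i\|b\|_{L_d(Q)}g(Q)$. Hence \eqref{test2} and
H\"older's inequality give
\begin{align*}
\int|b|\,|Du|\,dg&\le N\sum_{i\ge0}2^{id/p_*}\sum_Q
\Big(\int_{9Q}f\,dx\Big)^{1/p_*}\|b\|_{L_d(Q)}\,g(Q)\\
&\le N2^{-nd/p_*}\sum_{i\ge0}A_i,
\end{align*}
where $9Q$ is the concentric dilate of $Q$ and
$$
A_i=2^{id/p_*}\Big(\sum_Q\|b\|^q_{L_d(Q)}g^q(Q)\Big)^{1/q}.
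$$

Let $\varepsilon=(d/p_1-d/p_*)/(2d+2)>0$. Because
$J(2^{-id})\le Ni^{1-1/d}$, the exponential factors in \eqref{om} are at
most $N2^{\varepsilon i}$ for $s\ge2^{-id}$. Apply the first estimate in
\eqref{om} to the union of the $l$ cubes with the largest $g(Q)$. It shows
that the $l$th largest value is at most
$N2^{\varepsilon i-id/p_*}l^{-1/q}$. There are at most $N2^{id}$ cubes.
Therefore the cubes with $\|b\|_{L_d(Q)}\le2^{-2\varepsilon i}$ contribute
to $A_i$ at most $N(i+1)2^{-\varepsilon i}$.

The number of the remaining cubes is at most $N2^{2d\varepsilon i}$. By the
second estimate in \eqref{om}, each of them has
$g(Q)\le N2^{\varepsilon i-id/p_1}$. Their contribution is thus at most
$$
N2^{(2d+1)\varepsilon i+id/p_*-id/p_1}=N2^{-\varepsilon i}.
$$
So $\sum_iA_i\le N$, which completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm main} and
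\ref{thm Lp}]
Partition $\bR^d$ into equal cubes $Q_z$ of diameter $1/2$ with centers
$z$. By Lemma \ref{lem T}, if $|\Gamma|\le s$,
\begin{equation}\label{cell}
P_x(x_1\in\Gamma\cap Q_z)\le Ne^{-\mu|x-z|^2}\omega(s).
\end{equation}
Summing over $z$ and using Theorem \ref{thm g} and \eqref{crit}, we get all
upper bounds in Theorem \ref{thm main}.

In Theorem \ref{thm Lp} we may take $t=1$ and $x=0$. If $p_*<r<p$, then
$\omega(s)\le Ns^{1/r}$ for $s\le1$. Applying \eqref{cell} to the level
sets of $f$, we find
$$
T_1(fI_{Q_z})(0)\le Ne^{-\mu|z|^2}\|fI_{Q_z}\|_{L_{r,1}}
\le Ne^{-\mu|z|^2}\|f\|_{L_p(Q_z)} .
$$
Summation over $z$ gives \eqref{Lp} with a smaller $\mu$. If
$(d-2)\delta>2$, the first of these two inequalities holds with $r=p_*$.
The same is true if $b\in L_{d,1}$, since then
$J\le d\|b\|_{L_{d,1}}$ and this norm is invariant under our scaling. This
proves the Lorentz estimates.
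\end{proof}

\begin{proof}[Proof of the estimates in Theorem \ref{thm ABP}]
Take any process corresponding to $L$. By \eqref{Lp}, for $r>p_*$ and
$f\ge0$,
\begin{equation}\label{pot}
E_x\int_0^Tf(t,x_t)\,dt\le N\int_0^Tt^{-d/(2r)}\|f(t,\cdot)\|_{L_r}\,dt .
\end{equation}
By \eqref{K1} there is $N_1$ such that
$P_x(\tau_R(0)>N_1R^2)\le1/2$ for all $x\in B_R$. Together with
\eqref{pot} and the Markov property this gives, for $r>\max(p_*,d/2)$,
\begin{equation}\label{pot2}
E_x\int_0^{\tau_R(0)}f(x_t)\,dt\le NR^{2-d/r}\|f\|_{L_r(B_R)} .
\end{equation}
For smooth $u$ the assertions follow from It\^o's formula, these two
estimates with $r=p$, and H\"older's inequality in $t$.

In general, apply It\^o's formula to mollifications $u^\varepsilon$ in a
relatively compact subdomain. Choose $r\in(p_*,d)$, $r\le p$, such that
$d/(2r)<1$ in (i) and $d/(2r)<1-1/p$ in (ii). By Sobolev's embedding,
locally $\|b\,Dv\|_{L_r}\le N\|v\|_{W^2_r}$. So
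$L(u^\varepsilon-u)\to0$ in $L_r$ in case (i), and
$(\partial_t+L)(u^\varepsilon-u)\to0$ in $L_p(dt;L_r)$ in case (ii). By
\eqref{pot2} and \eqref{pot} with this $r$, the expected integrals of these
errors tend to zero. We let $\varepsilon\downarrow0$ and then exhaust the
domain.
\end{proof}

\section{Examples and lower bounds}\label{sec ex}

We start with $b=0$. The construction is the staircase laminate used in
\cite{CTW}, which we present through a differential inequality. Fix $m$
with $p_m=p_*$. For smooth periodic $\phi$ and smooth periodic
$\bS_\delta$-valued $a$ write
$$
f_{a,\phi}=(\tr a+a^{ij}D_{ij}\phi)_+ .
$$

\begin{lemma}\label{lem lam}
Let $G\ge0$ be continuous and nondecreasing on $[0,\infty)$,
$\theta\in[\theta_m/2,\theta_m]$, $r=r_m(\theta)$, and $T\ge0$. Then, with
$N=N(d,\delta)$,
$$
\inf_{a,\phi}\av{G(f_{a,\phi})}\le Ne^{-rT}G(de^T)
+N\int_0^Te^{-rt}G\big(m(\theta_m-\theta)e^t/\delta\big)\,dt .
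$$
\end{lemma}

\begin{proof}
For $\lambda\in\bR^d$ put
$$
W(\lambda)=\inf_\phi\av{G(F(\operatorname{diag}\lambda+D^2\phi)_+)} .
$$
Given $\phi$, mollify a Borel matrix $a$ attaining the minimum in
$F(I+D^2\phi)$. This shows that the infimum in the lemma is at most
$W(1,...,1)$. The function $W$ is symmetric, and
$0\le W(\lambda)\le G(F(\operatorname{diag}\lambda)_+)$.

Also $W$ is convex in each variable, and hence locally Lipschitz. Indeed,
let $\lambda=\alpha\lambda^++(1-\alpha)\lambda^-$, where $\lambda^\pm$
differ only in the first coordinate, and let $\phi^\pm$ be almost optimal
for $\lambda^\pm$. Take a smooth periodic $\psi(x^1)$ such that
$\lambda_1+\psi''$ stays between $\lambda_1^-$ and $\lambda_1^+$ and equals
$\lambda_1^\pm$ on two intervals of lengths close to $\alpha$ and
$1-\alpha$. Add to it $n^{-2}\zeta^\pm(x^1)\phi^\pm(nx)$, where
$\zeta^\pm$ are cutoff functions supported in these intervals. Let the
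integer $n\to\infty$, and then let $\zeta^\pm$ tend to the indicators of
the intervals. This proves the convexity.

Let $v_i$ have $i$ coordinates equal to $-\theta$ and the others equal to
$1$, and put $w_i(t)=W(e^tv_i)$. We pass from $e^tv_i$ to
$(1+\varepsilon)e^tv_i$ by changing one coordinate at a time. A coordinate
$1$ is a convex combination of $1+\varepsilon$ and $-\theta$, in which
$-\theta$ has weight $\varepsilon/(1+\theta+\varepsilon)$. A coordinate
$-\theta$ is a convex combination of $-(1+\varepsilon)\theta$ and $1$, in
which $1$ has weight $\varepsilon\theta/(1+\theta+\varepsilon\theta)$. By
the above properties of $W$, for $i<m$,
\begin{multline*}
w_i(t)\le\Big(1-\varepsilon\,\frac{d-i+i\theta}{1+\theta}\Big)
w_i\big(t+\ln(1+\varepsilon)\big)\\
+\frac\varepsilon{1+\theta}\big((d-i)w_{i+1}(t)+i\theta w_{i-1}(t)\big)
+O(\varepsilon^2).
\end{multline*}
Thus $w_i'\ge(\cA w)_i$ almost everywhere. By \eqref{pair}, the function
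$S=\sum_{i<m}\kappa_iw_i$ satisfies $S'\ge rS-Nw_m$. Consequently,
$$
w_0(0)\le S(0)\le e^{-rT}S(T)+N\int_0^Te^{-rt}w_m(t)\,dt .
$$
It remains to note that $F(\operatorname{diag}v_i)\le d$ and
$F(\operatorname{diag}v_m)=m(\theta_m-\theta)/\delta$.
\end{proof}

Given $a,\phi$, and $\varepsilon\in(0,1)$, consider the process with
diffusion matrix $a(x/\varepsilon)$ and $b=0$. Put
$f^\varepsilon(x)=f_{a,\phi}(x/\varepsilon)$. The function
$u=|x|^2+2\varepsilon^2\phi(x/\varepsilon)$ satisfies
$Lu\le f^\varepsilon$. So, for bounded stopping times $\sigma\le\tau$,
\begin{equation}\label{ito}
E_0\int_\sigma^\tau f^\varepsilon(x_t)\,dt\ge d\delta E_0(\tau-\sigma)
-4\varepsilon^2\sup|\phi| .
\end{equation}
In particular, for small $\varepsilon$,
\begin{equation}\label{ito2}
\int_1^2T_tf^\varepsilon(0)\,dt\ge d\delta/2 .
\end{equation}

\begin{proof}[Proof of the negative assertions in Theorems \ref{thm Lp} and
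\ref{thm ABP}]
In Lemma \ref{lem lam} take $G(x)=x^{p_*}$ and $\theta<\theta_m$, and let
$T\to\infty$. By \eqref{mono}, the infimum is at most
$N(\theta_m-\theta)^{p_*-1}$. Since $p_*>1$, it is zero.

Hence, for $p\le p_*$, the $L_p$-norms of $f^\varepsilon$ over unit balls
can be made uniformly as small as we wish. Then \eqref{ito2} contradicts
\eqref{krylov} and \eqref{Lp}. Next, use \eqref{ito} with $\sigma=0$ and
$\tau=\tau_1(0)\wedge1$, noting that $E_0\tau\ge N^{-1}$ by \eqref{K3}. It
shows that the solutions of $Lu=-f^\varepsilon$ in $B_1$ and of
$\partial_tu+Lu=-f^\varepsilon$ in $(0,1)\times B_1$ with zero boundary
data are at least $N^{-1}$ at the origin. So both estimates in Theorem
\ref{thm ABP} fail.

For $p\le d/2$ in (i) and $p\le d/2+1$ in (ii), they already fail for the
Laplacian, since its Green's functions are not in $L_{p/(p-1)}$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm main}]
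\emph{The bound $s^{1/p_*}/N$.} Put $\Lambda=s^{-1/p_*}$. In Lemma
\ref{lem lam} take $\theta=\theta_m$, $e^T=\Lambda$, and
$G(x)=x+A(x-d\Lambda)_+^d$, where $A$ is large. We obtain $a,\phi$ such
that $f_{a,\phi}=f_1+f_2$, where
$$
0\le f_1\le d\Lambda,\qquad\av{f_1}\le N\Lambda s,\qquad f_2\ge0,\qquad
\av{f_2^d}\le N/A .
$$
By \eqref{Lp} with $p=d$, for a suitable $A$ the contribution of $f_2$ to
\eqref{ito2} is at most $d\delta/4$. Then, with
$f_1^\varepsilon=f_1(\cdot/\varepsilon)$, the semigroup property gives
$\sup T_1f_1^\varepsilon\ge d\delta/4$.

Let $\Omega_0$ be the supremum of $P_x(x_1\in\Gamma)$ over $x$ and
$|\Gamma|\le s$ for this particular process. For any Borel $\Gamma$ we have
$P_x(x_1\in\Gamma)\le(1+|\Gamma|/s)\Omega_0$. Apply this to the level sets
of $h=f_1^\varepsilon I_{Q_z}$, with $Q_z$ as in \eqref{cell}:
$$
T_1h\le\Big(d\Lambda+s^{-1}\int h\,dx\Big)\Omega_0\le N\Lambda\Omega_0 .
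$$
Using \eqref{loc} and summing over $z$, we get
$T_1f_1^\varepsilon\le N\Lambda\Omega_0$. Thus
$\Omega_0\ge N^{-1}s^{1/p_*}$, which finishes the proof of (i) and (iii).

\emph{The bound in (ii).} Here $p_*=p_1$. Put $\gamma=d/p_1>1$ and
$\rho=s^{1/d}/2$, so that $|B_\rho|\le s$. For $c\in(0,1/2]$ define
$$
a=\delta I+(\delta^{-1}-\delta)\frac{x\otimes x}{\rho^2+|x|^2},\qquad
V=\frac c2\ln\frac{1+|x|^2}{\rho^2+|x|^2},\qquad b=\frac12\,aDV .
$$
Then $a\in\bS_\delta$ and $\|b\|_{L_d}\le Nc\ln^{1/d}(2/\rho)$. So
Assumption \ref{ass} holds for $c=c_0\ln^{-1/d}(2/\rho)$ with a small
$c_0=c_0(d,\delta,\|b\|)>0$.

Let $\alpha=(\delta\rho^2+\delta^{-1}|x|^2)/(\rho^2+|x|^2)$ be the radial
eigenvalue of $a$. For radial $w$,
$$
D_i(wa^{ij})=\big[(w\alpha)'+(d-1)w(\alpha-\delta)/|x|\big]x^j/|x| .
$$
This vanishes for $w=\alpha^{-1}(\delta^2\rho^2+|x|^2)^{(\gamma-d)/2}$.
With $\nu=we^V$ we therefore have $Lu=(2\nu)^{-1}D_i(\nu a^{ij}D_ju)$. The
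coefficients are smooth and bounded, so the process is conservative and
symmetric with respect to $\nu\,dx$. Hence this measure is invariant, and
\eqref{loc} gives
$$
\int_{B_\rho}\nu\,dx=\int\nu\,T_1I_{B_\rho}\,dx
\le N\Omega(s)\int\nu e^{-\mu|x|^2}\,dx .
$$
The last integral is at most $N$, since
$\nu\le N|x|^{\gamma-d}(1+|x|^{-1/2})$. The left-hand side is at least
$N^{-1}\rho^{\gamma-c}\ge N^{-1}s^{1/p_*}e^{\ell(s)/N}$. This completes the
proof of Theorem \ref{thm main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{As} K. Astala, {\em Area distortion of quasiconformal mappings},
Acta Math. 173 (1994), 37--60.

\bibitem{AIM} K. Astala, T. Iwaniec, and G. Martin, {\em Pucci's conjecture
and the Alexandrov inequality for elliptic PDEs in the plane}, J. Reine
Angew. Math. 591 (2006), 49--74.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, ``Fully nonlinear elliptic
equations'', Amer. Math. Soc., Providence, RI, 1995.

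\bibitem{CNS} L. Caffarelli, L. Nirenberg, and J. Spruck, {\em The
Dirichlet problem for nonlinear second order elliptic equations, III},
Acta Math. 155 (1985), 261--301.

\bibitem{CTW} S. Chen, N.S. Trudinger, and X.-J. Wang, {\em Sharp maximum
estimates for linear uniformly elliptic equations with measurable
coefficients}, arXiv:2610.23596.

\bibitem{DKM} P. Daskalopoulos, T. Kuusi, and G. Mingione, {\em Borderline
estimates for fully nonlinear elliptic equations}, Comm. Partial
Differential Equations 39 (2014), 574--590.

\bibitem{DK} H. Dong and N.V. Krylov, {\em Aleksandrov's estimates for
elliptic equations with drift in Morrey spaces containing $L_d$},
arXiv:2103.03955.

\bibitem{Ev} L.C. Evans, {\em Periodic homogenisation of certain fully
nonlinear partial differential equations}, Proc. Roy. Soc. Edinburgh Sect.
A 120 (1992), 245--265.

\bibitem{FS} E.B. Fabes and D.W. Stroock, {\em The $L^p$-integrability of
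Green's functions and fundamental solutions for elliptic and parabolic
equations}, Duke Math. J. 51 (1984), 997--1016.

\bibitem{Gu} A. Guerra, {\em Quasiconvexity of the Burkholder function on
symmetric matrices}, arXiv:2608.23388.

\bibitem{HW} J.-Y. Hung and N. Wu, {\em Sharp $L^q$ estimate of adjoint
problem and Pucci conjecture}, arXiv:2610.19633.

\bibitem{KLS} R. Koekoek, P.A. Lesky, and R.F. Swarttouw, ``Hypergeometric
orthogonal polynomials and their $q$-analogues'', Springer, Berlin, 2010.

\bibitem{Kr} N.V. Krylov, {\em On diffusion processes with drift in
$L_d$}, arXiv:2001.04950.

\bibitem{Kr1} N.V. Krylov, {\em On stochastic equations with drift in
$L_d$}, arXiv:2001.04008.

\bibitem{Kr2} N.V. Krylov, {\em On diffusion processes with drift in a
Morrey class containing $L_{d+2}$}, arXiv:2104.05603.

\bibitem{KT} H.-J. Kuo and N.S. Trudinger, {\em New maximum principles for
linear elliptic equations}, Indiana Univ. Math. J. 56 (2007), 2439--2452.

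\bibitem{Li} P.-L. Lions, {\em Some recent results in the optimal control
of diffusion processes}, Stochastic analysis (Katata/Kyoto, 1982),
North-Holland, Amsterdam, 1984, 333--367.

\bibitem{MTY} G.N. Memana, N.S. Trudinger, and P.-L. Yung, {\em Fractional
elementary symmetric functions and Hessian estimates in the plane},
arXiv:2610.19410.

\bibitem{Mi} J. Milnor, ``Morse theory'', Princeton Univ. Press, Princeton,
NJ, 1963.

\bibitem{Pu} C. Pucci, {\em Operatori ellittici estremanti}, Ann. Mat. Pura
Appl. 72 (1966), 141--170.

\bibitem{Sv} V. \v Sver\'ak, {\em New examples of quasiconvex functions},
Arch. Rational Mech. Anal. 119 (1992), 293--300.

\bibitem{Sz} G. Szeg\H o, ``Orthogonal polynomials'', 4th ed., Amer. Math.
Soc., Providence, RI, 1975.

\end{thebibliography}
\end{document}
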